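# Hyperbolic subgroups of Thompson's group V are virtually free

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every finitely generated acylindrically hyperbolic subgroup of Thompson's group $V$ is virtually free. In particular, $V$ contains no closed hyperbolic surface group and no one-ended hyperbolic group. This follows from a structure theorem: a finitely generated subgroup of $V$ either contains a lamplighter group, or virtually maps with finite kernel to a direct product of free groups. The finite kernel cannot be removed, and the example showing this also disproves Brough's conjecture on poly-context-free groups.

## 1. Introduction

Bleak, Matucci and Neunhöffer asked in 2013 whether closed hyperbolic surface groups embed in $V$ [BMN, Question 7]. Belk, Bleak, Matucci and Zaremsky asked whether any one-ended hyperbolic group does [BBMZ, Question 4.7]. We answer both questions.

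### Previous results

Bleak and Salazar-Díaz proved that $\mathbb Z^2*\mathbb Z$ does not embed in $V$ [BS]. Corwin and Haymaker deduced which right-angled Artin groups do [CH]. Further obstructions appear in [BCR, HSZ].

D'Angeli, Matucci, Perego and Rodaro introduced transition groups of context-free graphs [DMPR]. Jaspars [J] and, independently, Bodart, D'Angeli, Perego and Rodaro [BDPR] showed that these are exactly the finitely generated subgroups of $V$. It is also proved in [BDPR] that such a group is virtually abelian or contains a non-abelian free semigroup.

For the smaller Thompson groups $F<T<V$ the answers were known. Non-abelian subgroups of $F$ contain $\mathbb Z\wr\mathbb Z$ [GS]. In 2026, Matte Bon and Triestino proved that a finitely generated subgroup of $T$ is virtually free or contains $\mathbb Z^2$ (see [DEKK, §1]). Building on this, Dinamarca, Escayola, Kim and Koberda showed that finitely generated acylindrically hyperbolic subgroups of $T$ are virtually free [DEKK].

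### New results

**Theorem A.** *Every finitely generated acylindrically hyperbolic subgroup of $V$ is virtually free. Hence a word-hyperbolic group embeds in $V$ if and only if it is virtually free. In particular, no closed hyperbolic surface group embeds in $V$.*

A *lamplighter* is a group $\mathbb Z\wr\mathbb Z$ or $(\mathbb Z/p)\wr\mathbb Z$ with $p$ prime. A finitely generated group is *poly-context-free* if its word problem is a finite intersection of context-free languages. Let $\mathfrak C=\{0,1\}^{\mathbb N}$. For $G\le V$ and a finite set $X\subset\mathfrak C$, let $G^0_X$ be the group of elements of $G$ that fix a neighbourhood of $X$ pointwise.

**Theorem B.** *For a finitely generated subgroup $G\le V$, the following are equivalent.*

1. *$G$ contains no lamplighter.*
2. *$G_X^0$ is finite for some finite $X\subset\mathfrak C$.*
3. *A finite-index subgroup of $G$ has a homomorphism with finite kernel to a direct product of finitely many free groups.*
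4. *$G$ is poly-context-free.*

**Corollary C.**

- (a) *A finitely generated subgroup of $V$ is virtually free, or contains $\mathbb Z^2$, or contains some $(\mathbb Z/p)\wr\mathbb Z$.*
- (b) *A free product of two nontrivial finitely generated groups embeds in $V$ if and only if both are virtually free.*
- (c) *A finitely generated group of finite virtual cohomological dimension embeds in $V$ if and only if it is virtually a subgroup of a direct product of finitely many free groups.*

The "if" directions in Theorem A and Corollary C are known. The group $V$ contains free groups, and the class of groups embedding in $V$ is closed under finite direct products and finite-index overgroups (see [BMN, BCR]).

Brough conjectured that every poly-context-free group is virtually a subgroup of a direct product of free groups [Bro]. Theorem B proves this for subgroups of $V$ up to a finite kernel. That kernel is unavoidable.

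**Theorem D.** *There is a finitely generated $G\le V$ with a central involution $\zeta$ such that $G/\langle\zeta\rangle$ embeds in a direct product of two free groups, and $\zeta$ lies in every finite-index subgroup of $G$. Thus $G$ is poly-context-free but not residually finite, and Brough's conjecture is false.*

### Method

The idea of [DMPR] is to study a group through Schreier graphs with finitely many cone types. In that paper, nested cones of the same type give elements of infinite order, quasi-transitive graphs give virtual subgroups of products of free groups, and a comb-shaped graph gives $\mathbb Z\wr\mathbb Z$.

We use the dynamics of $V$ to show that the last two behaviours are essentially exhaustive. Revealing pairs, together with the nested-cone argument (Lemma 2), give contraction on minimal sets. The main new step, Proposition 8, uses this contraction to control the germ stabilisers of several points at once. The use of germ stabilisers as a semicontinuous family of subgroups follows Le Boudec and Matte Bon [LM].

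## 2. Preliminaries

The group $V$ consists of the homeomorphisms of $\mathfrak C$ that are locally prefix replacements $u\omega\mapsto v\omega$. Groups act on the left. We write $G_x$ for the stabiliser of $x$.

If $g$ has the form $u\omega\mapsto v\omega$ near $x$, put $\ell(g,x)=|v|-|u|$. This is well defined, and $\ell(gh,x)=\ell(g,hx)+\ell(h,x)$. For $u\ne v$, the equation $u\omega=v\omega$ has at most one solution, which is periodic. This gives the following fact.

**(V1)** *The map $\ell(\cdot,x)$ embeds $G_x/G_x^0$ in $\mathbb Z$. If $g\in G_x\setminus G_x^0$, then $x$ is eventually periodic and is an isolated fixed point of $g$.*

We also use the standard description of the dynamics of one element, obtained from revealing pairs ([Bri, §10]; see [HM, §5]).

**(V2)** *Every element of $V$ has a positive power $f$ with the following properties.*

- *The set $I(f)=\{x:f\in V_x^0\}$ is clopen.*
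- *The other fixed points of $f$ form a finite set $A(f)\sqcup R(f)$.*
- *If $K$ is compact and disjoint from $I(f)\cup R(f)$, and $U\supset A(f)$ is open, then $f^nK\subset U$ for all large $n$.*

We call such an $f$ *revealed*. Conjugates of revealed elements are revealed.

A subgroup $G\le V$ acts diagonally on $\mathfrak C^k$. For $y\in\mathfrak C^k$ put $G_y^0=\bigcap_iG^0_{y_i}$, with $G^0_y=G$ if $k=0$. A *minimal set* is a minimal nonempty closed invariant set. Every orbit closure contains one, and coordinate projections of minimal sets are minimal.

If $g\in G_y^0$, then $g\in G^0_{y'}$ for all $y'$ near $y$. This has the following consequences.

**(SC)** *Let $N\lhd G$. The functions $y\mapsto|G_y^0N/N|$ and $(y,z)\mapsto|G_y^0z|$, with values in $\mathbb N\cup\{\infty\}$, are invariant and lower semicontinuous. Hence they do not increase when a point is replaced by a point of its orbit closure, and they are constant on minimal sets. If $|G_y^0N/N|$ is finite on a minimal set, then $y\mapsto G_y^0N$ is locally constant on that set.*

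In Sections 3–6, $G\le V$ is generated by a finite symmetric set $S$.

## 3. Context-free graphs of germs

Choose $d$ such that each $s\in S$ acts as a single prefix replacement on every cylinder $u\mathfrak C$ with $|u|=d$.

The first lemma says that the graph of germs at an eventually periodic point is a context-free graph (compare [J, BDPR]). The second is the nested-cone argument of [DMPR, §5].

**Lemma 1.** *If $x$ is eventually periodic, the words in $S$ that represent elements of $G_x^0$ form a context-free language.*

*Proof.* Write $x=uv^\infty$ with $|u|\ge d$. The germ at $x$ of any element is the germ of a map $uv^k\omega\mapsto\sigma\omega$ with $k\ge0$. The pair $(\sigma,k)$ is unique up to the moves $(\sigma,k)\leftrightarrow(\sigma v,k+1)$. Call it *normal* if $k$ is least subject to $|\sigma|\ge d$. The identity has normal pair $(u,0)$.

Store a normal pair as the stack $\sigma\#^k\bot$, with its top on the left. Applying a generator rewrites the first $d$ letters of $\sigma$. If $|\sigma|\ge2d+|v|$, the result is still normal. Otherwise a bounded number of moves, within a bounded top part of the stack, restores normality.

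So a pushdown automaton reading a word from right to left can track its germ, and accept when the stack is $u\bot$. Context-free languages are closed under reversal. ∎

**Lemma 2.** *The closure of an infinite $G$-orbit in $\mathfrak C$ contains a point $x$ with $G_x\ne G_x^0$.*

*Proof.* The orbit contains an infinite path $x_0,x_1,\dots$ of distinct points, with $x_{i+1}=s_ix_i$ and $s_i\in S$. Define heights by $h_0=0$ and $h_{i+1}=h_i+\ell(s_i,x_i)$.

If the heights are bounded below, then infinitely many $i$ satisfy $h_j\ge h_i$ for all $j\ge i$. If not, infinitely many $i$ satisfy $h_j\ge h_i$ for all $j\le i$. In either case, two of the corresponding points have the same prefix $u$ of length $d$. Following the path between them forwards or backwards gives a path from some $y\in u\mathfrak C$ to some $y'\in u\mathfrak C\setminus\{y\}$ that never drops below its initial height.

Let $g$ be the product of the generators along this path. None of them reads the part of $y$ after $u$. So $g$ acts on all of $u\mathfrak C$ as $u\omega\mapsto u'\omega$, with $|u'|\ge d$. Since $y'\in u\mathfrak C\setminus\{y\}$, we have $u'=uv$ with $v$ nonempty. Then $g^ny\to x=uv^\infty$, and $g\in G_x\setminus G_x^0$. ∎

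## 4. Producing lamplighters

Elements that are trivial near the attracting and repelling points of another element were exploited in [BS]. We show that one such element already yields a lamplighter.

**Lemma 3.** *Let $f$ be revealed, and suppose $h\in V^0_{A(f)\cup R(f)}$ moves a point outside $I(f)$. Then $\langle f,h\rangle$ contains a lamplighter that contains a positive power of $f$.*

*Proof.* Write $I=I(f)$. Let $K$ be the closure of the set of points outside $I$ that are moved by $h$. It is nonempty, compact and disjoint from $I\cup A(f)\cup R(f)$. By (V2), there is a positive power $t$ of $f$ such that the sets $K_i=t^iK$, $i\in\mathbb Z$, are pairwise disjoint. They are also disjoint from $I$.

The element $h_i=t^iht^{-i}$ is supported in $I\cup K_i$. Put
$$w=h_0^{-1}h_2h_1^{-1}h_0.$$
Then $w\neq1$, because $h_1$ moves a point of $K_1$ and $h_2$ does not.

We claim that $w$ fixes each $x\in I$. We have $hx\in I\cup K_0$.

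- If $hx\in K_0$, then $h_1$ and $h_2$ fix $hx$, so $wx=x$.
- If $hx\in I$, then $h_ix=hx$ for every $i$. So $h_1^{-1}h_0$ and $h_0^{-1}h_2$ both fix $x$.

Thus $w$ is supported in $K_0\cup K_1\cup K_2$. Its conjugates by the powers of $t^3$ have pairwise disjoint supports, so $\langle w,t^3\rangle\cong\langle w\rangle\wr\mathbb Z$. If $w$ has finite order, replace it by a power of prime order. ∎

**Proposition 4.** *If $G$ contains no lamplighter, then $G_X^0=1$ for some finite set $X$ of eventually periodic points.*

*Proof.* Let $I$ be the intersection of the sets $I(f)$ over all revealed $f\in G$. It is closed and invariant. By (V1) and (V2), $G_x=G_x^0$ for all $x\in I$. By Lemma 2, all orbits in $I$ are finite.

So for $x\in I$ the group $G_x^0$ has finite index. It is therefore finitely generated, and fixes a single neighbourhood of $x$ pointwise. By compactness, some finite-index subgroup $G_1$ fixes an open set $O\supset I$ pointwise.

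By compactness again, there are revealed $f_1,\dots,f_r\in G$ with $\bigcap_i I(f_i)\subset O$. Let $X=\bigcup_i(A(f_i)\cup R(f_i))$. Its points are eventually periodic by (V1).

A nontrivial element of $G_1\cap G_X^0$ would move a point outside $O$, hence outside some $I(f_i)$. Lemma 3 would then give a lamplighter. So $G_1\cap G_X^0=1$, and $G_X^0$ is finite. Eventually periodic points are dense, so adding finitely many of them to $X$ makes $G_X^0$ trivial. ∎

## 5. Minimal sets

An infinite minimal set $Z\subset\mathfrak C$ has no isolated points. So it is uncountable, and contains a point that is not eventually periodic. Also, by (V1), an element of $G$ that fixes a neighbourhood of $z$ in $Z$ pointwise belongs to $G_z^0$.

We say that sets $\Sigma_n$ *shrink to* $A$ if every neighbourhood of $A$ contains $\Sigma_n$ for all large $n$. The next lemma adapts an argument of Hurtado and Militon [HM, §5] to a minimal set.

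**Lemma 5.** *Let $Z\subset\mathfrak C$ be an infinite minimal set. There are nonempty finite sets $A,R\subset Z$ and elements $g_n\in G$ such that the sets $g_nK$ shrink to $A$ for every compact $K\subset Z\setminus R$.*

*Proof.* By Lemma 2, (V1) and (V2), some revealed $f\in G$ has $Z\not\subset I(f)$. By minimality, the translates of $\mathfrak C\setminus I(f)$ cover $Z$. So there are conjugates $f_1,\dots,f_r$ of $f$ with $Z\cap\bigcap_i I(f_i)=\emptyset$. Put
$$I_j=\bigcap_{i\le j}I(f_i),\qquad A_j=\bigcup_{i\le j}A(f_i),\qquad R_j=\bigcup_{i\le j}R(f_i).$$

We claim that for every compact $K$ disjoint from $I_j\cup R_j$ and every open $U\supset A_j$, some $g\in G$ fixes $I_j$ pointwise and satisfies $gK\subset U$. For $j=1$ this is (V2).

Assume the claim for $j$, and let $K,U$ be given for $j+1$. The compact set $K\cap I_j$ misses $I(f_{j+1})\cup R(f_{j+1})$. Each point of $A_j$ is fixed by $f_{j+1}$ or attracted to $A(f_{j+1})$. So for some large $n$,
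$$f_{j+1}^n\big((K\cap I_j)\cup A_j\big)\subset U.$$
By induction, some $g$ fixes $I_j$ pointwise and maps the compact set $K\setminus I_j$ into $f_{j+1}^{-n}U$. The element $f_{j+1}^ng$ proves the claim for $j+1$.

Now take $j=r$. Let $g_n$ map $\{z\in Z:\operatorname{dist}(z,R_r)\ge1/n\}$ into the $1/n$-neighbourhood of $A_r$. Since $Z$ is closed and invariant, the sets $A=A_r\cap Z$ and $R=R_r\cap Z$ have the shrinking property. The set $A$ is nonempty because $Z$ is infinite, and we may enlarge $R$ to be nonempty. ∎

Call $Z$ *totally minimal* if it is minimal for every finite-index subgroup of $G$.

**(TM)** *A locally constant equivariant map from a totally minimal set to a $G$-set is constant.*

Indeed, its image is finite, so each fibre is a closed set preserved by a finite-index subgroup.

**Lemma 6.** *Every minimal set $Z\subset\mathfrak C$ is a finite disjoint union of totally minimal sets for some finite-index subgroup of $G$.*

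*Proof.* This is clear if $Z$ is finite, so let $Z$ be infinite. If $H\lhd G$ has finite index, the translates of an $H$-minimal subset partition $Z$ into finitely many infinite clopen pieces, which $G$ permutes.

Choose a point outside $R$ in each piece. For large $n$, the images of these points under $g_n$ lie in distinct pieces, each of which meets $A$. So there are at most $|A|$ pieces.

Choose $H$ with the largest number of pieces. Any finite-index subgroup of $H$ contains a finite-index normal subgroup of $G$, and that subgroup has the same pieces. So the pieces are totally minimal for $H$. ∎

For a totally minimal $Z\subset\mathfrak C$, put $N_Z=\bigcap_{z\in Z}G_z^0$. This is a normal subgroup. If $Z$ is infinite, it is the kernel of the action on $Z$.

Call $Z$ *tame* if $G_z^0=N_Z$ for all $z\in Z$, and *wild* otherwise. In the tame case the graphs of germs over $Z$ are Cayley graphs of $G/N_Z$. A finite totally minimal set is a single point, so it is tame.

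**Lemma 7.** *If $Z$ is tame, then $G/N_Z$ is virtually free. If $Z$ is wild, then $G_z^0/N_Z$ is infinite for every $z\in Z$.*

*Proof.* If $Z$ is a point, $G/N_Z$ is cyclic by (V1). If $Z$ is infinite and tame, it contains an eventually periodic point $x$ by Lemma 2 and (V1), and $N_Z=G_x^0$. By Lemma 1, $G/N_Z$ has context-free word problem. It is therefore virtually free, by the Muller–Schupp theorem [MS, Du].

If some $G_z^0/N_Z$ is finite, then $z\mapsto G_z^0$ is locally constant on $Z$ by (SC). It is constant by (TM), so $Z$ is tame. ∎

## 6. Germ stabilisers of several points

**Proposition 8.** *Let $Z\subset\mathfrak C$ be infinite and totally minimal. Let $Y\subset\mathfrak C^k\times Z$ be minimal, with projection $Y'\subset\mathfrak C^k$. Then one of the following holds.*

- (i) *$G^0_{(y,z)}$ has finite index in $G_y^0$ for some $(y,z)\in Y$.*
- (ii) *$Y=Y'\times Z$, and $G_y^0z$ is infinite for all $(y,z)\in Y$.*

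*Proof.* By (SC), $|G_y^0z|$ is constant on $Y$. Suppose it is finite. Since $Y$ projects onto $Z$, we can choose $(y,z)\in Y$ with $z$ not eventually periodic. Then $G^0_{(y,z)}=G_y^0\cap G_z$ by (V1), and (i) holds.

Suppose it is infinite. Take $A=\{\alpha_1,\dots,\alpha_m\}$, $R$ and $g_n$ from Lemma 5.

*Step 1: for each $y\in Y'$ there is an $i$ with $(y,\alpha_i)\in Y$.*

Choose $z$ with $(y,z)\in Y$. Along a subsequence, $g_n^{-1}(y,z)$ converges to some $(y',z')\in Y$. Since $G_{y'}^0z'$ is infinite, there is $s\in G_{y'}^0$ with $sz'\notin R$.

For large $n$ in the subsequence, $s$ fixes $g_n^{-1}y$, and the points $sg_n^{-1}z$ lie in one compact subset of $Z\setminus R$. Hence the points
$$g_nsg_n^{-1}(y,z)=(y,\;g_nsg_n^{-1}z)\in Y$$
accumulate at a point of $\{y\}\times A$. That point lies in the closed set $Y$.

*Step 2: $Y$ has nonempty interior in $Y'\times Z$.*

Consider the tuples $\beta\in Z^m$ such that, for every $y\in Y'$, some $(y,\beta_i)$ lies in $Y$. They form a closed invariant set, which is nonempty by Step 1. Let $M$ be a minimal subset of it.

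The $m$ closed sets $\{(y,\beta):(y,\beta_i)\in Y\}$ cover $Y'\times M$. So one of them, say the $i$-th, contains a set $U\times W$ with $U\subset Y'$ and $W\subset M$ nonempty and clopen. Writing $\pi_i$ for the $i$-th coordinate projection, we get $U\times\pi_i(W)\subset Y$.

Finitely many translates of $W$ cover $M$, and $\pi_i(M)=Z$. So finitely many translates of the closed set $\pi_i(W)$ cover $Z$. Hence $\pi_i(W)$ has nonempty interior in $Z$.

*Step 3: $Y=Y'\times Z$.*

The interior of $Y$ in $Y'\times Z$ is invariant and nonempty, so it equals $Y$ by minimality. Thus $Y$ is clopen, and is a finite union of clopen rectangles. The equivariant map $z\mapsto\{y:(y,z)\in Y\}$ is therefore locally constant. By (TM) it is constant, which proves (ii). ∎

Write $\operatorname{supp}_Z(g)$ for the closure of the set of points of $Z$ moved by $g$. If $Z$ is infinite and minimal, this set is empty or infinite. Consequently:

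**(∗)** *If the sets $\operatorname{supp}_Z(a_n)$ shrink to a finite set, then any given nontrivial homeomorphism of $Z$ equals $a_n|_Z$ for only finitely many $n$.*

**Lemma 9.** *If $Z$ is wild, there are elements $a_n\in G$ with pairwise distinct restrictions to $Z$ such that the sets $\operatorname{supp}_Z(a_n)$ shrink to a finite set $A\subset Z$.*

*Proof.* We first show by induction on $k\ge1$ that $G_y^0/N_Z$ is infinite for all $y\in Z^k$. The case $k=1$ is Lemma 7.

For the inductive step, by (SC) it suffices to check one point of each minimal set $Y\subset Z^k\times Z$. The product $Y'\times Z$ is not minimal, since it has the proper closed invariant subset $\{(y,y_1):y\in Y'\}$. So Proposition 8(i) holds at some $(y,z)\in Y$. At this point, $G^0_{(y,z)}/N_Z$ has finite index in the infinite group $G_y^0/N_Z$. This completes the induction.

Now take $A,R,g_n$ from Lemma 5, and choose $a\in G_R^0\setminus N_Z$. Then $\operatorname{supp}_Z(a)$ is a nonempty compact subset of $Z\setminus R$. The elements $a_n=g_nag_n^{-1}$ act nontrivially on $Z$, and their supports in $Z$ shrink to $A$. By (∗), a subsequence has pairwise distinct restrictions. ∎

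We can now discard wild coordinates.

**Proposition 10.** *Let $Z$ be wild, and let $Y\subset\mathfrak C^k\times Z$ be minimal, with projection $Y'\subset\mathfrak C^k$. If $G_p^0$ is finite for $p\in Y$, then $G_y^0$ is finite for $y\in Y'$.*

*Proof.* In case (i) of Proposition 8, the conclusion follows from (SC). We assume case (ii) and derive a contradiction. By (SC) and compactness, the set $E=\bigcup_{p\in Y}G_p^0$ is finite.

Take $a_n$ and $A$ from Lemma 9, and fix $y\in Y'$. Pass to a subsequence so that $a_ny\to y'\in Y'$. Put
$$c_n=a_na_{n+1}^{-1},\qquad\Sigma_n=\operatorname{supp}_Z(c_n).$$
The sets $\Sigma_n$ are nonempty and shrink to $A$. So
$$A'=\bigcap_m\overline{\bigcup_{n\ge m}\Sigma_n}$$
is a nonempty subset of $A$. We show that every $b\in G_{y'}^0$ preserves $A'$.

Let $d_n=b^{-1}c_n^{-1}bc_n$. For large $n$, the element $b$ lies in both $G^0_{a_ny}$ and $G^0_{a_{n+1}y}$. Since $c_n$ sends $a_{n+1}y$ to $a_ny$, it follows that $d_n\in G^0_{a_{n+1}y}$.

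Also, $\operatorname{supp}_Z(d_n)\subset\Sigma_n\cup b^{-1}\Sigma_n$, and these sets shrink to the finite set $A\cup b^{-1}A$. Fix $z\in Z$ outside that finite set. Then $d_n\in G_z^0$ for large $n$.

Since $(a_{n+1}y,z)\in Y'\times Z=Y$, we conclude that $d_n\in E$ for large $n$. As $E$ is finite, (∗) shows that $d_n$ acts trivially on $Z$ for large $n$. For these $n$, the elements $b$ and $c_n$ commute on $Z$, so $b\Sigma_n=\Sigma_n$. Hence $bA'=A'$.

Thus $G_{y'}^0$ has a finite orbit in $Z$, contradicting (ii). ∎

## 7. Proofs of Theorems A and B and Corollary C

### Proof of Theorem B

**(1) ⇒ (2) and (4).** Proposition 4 gives a finite set $X$ of eventually periodic points with $G_X^0=1$. The word problem is the intersection over $x\in X$ of the context-free languages of Lemma 1.

**(2) ⇒ (3).** List $X$ as a tuple and take a minimal set $Y\subset\mathfrak C^k$ in its orbit closure. By (SC), $G_y^0$ is finite on $Y$.

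Apply Lemma 6 to each coordinate projection of $Y$. Replace $G$ by the intersection of the resulting finite-index subgroups, and replace $Y$ by a subset that is minimal for this group. Every coordinate projection of $Y$ is now totally minimal.

By Proposition 10, we can delete the wild coordinates one at a time while keeping the germ stabilisers finite. We are left with tame sets $Z_1,\dots,Z_r$ such that $N_{Z_1}\cap\dots\cap N_{Z_r}$ is finite. (If $r=0$, then $G$ is finite.)

So $G\to\prod_iG/N_{Z_i}$ has finite kernel, and each factor is virtually free by Lemma 7. Restricting to a suitable finite-index subgroup gives (3).

**(3) ⇒ (1).** Solvable subgroups of free groups are cyclic. So a lamplighter in $G$ would have a finite-index subgroup with finite commutator subgroup. But a finite-index subgroup of a lamplighter contains an element $b\ne1$ of the base group and a nontrivial power $t$ of the shift. The commutators $[b,t^n]$ are pairwise distinct, a contradiction.

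**(4) ⇒ (1).** Finitely generated subgroups of poly-context-free groups are poly-context-free, and metabelian poly-context-free groups are virtually abelian [Bro]. Lamplighters are finitely generated and metabelian, but not virtually abelian. ∎

**Lemma 11.** *Suppose $G$ satisfies (3) and is not virtually free. Then some finite-index subgroup $G_1$ has infinite normal subgroups $N,N'$ such that $K=N\cap N'$ is finite and $G_1/K$ is torsion-free. Each $a\in N$ is centralised by a finite-index subgroup of $N'$.*

*Proof.* Choose a finite-index subgroup $G_1$ and normal subgroups $N_1,\dots,N_r$ of $G_1$ with free quotients and finite intersection, with $r$ least. A finite-by-free group is virtually free, because the extension splits. So $r\ge2$.

By minimality of $r$, both $N=N_1$ and $N'=N_2\cap\dots\cap N_r$ are infinite. The group $G_1/K$ embeds in a product of free groups, so it is torsion-free. Finally, the $N'$-conjugates of $a\in N$ lie in the finite set $aK$. ∎

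### Proof of Theorem A

Let the finitely generated group $G\le V$ act acylindrically and non-elementarily on a hyperbolic space. We use three standard facts about such actions [O].

- A subgroup containing a loxodromic element is virtually cyclic or contains a non-abelian free group.
- The centraliser of a loxodromic element is virtually cyclic.
- Finite-index subgroups and infinite normal subgroups act non-elementarily. In particular, they contain loxodromic elements and are not virtually cyclic.

By (V2) there is a revealed loxodromic element $f\in G$. Put $X=A(f)\cup R(f)$. This set is nonempty because $f\ne1$, so $\langle f\rangle\cap G_X^0=1$ by (V1).

By the first fact, no lamplighter in $G$ contains a positive power of $f$. By Lemma 3, every element of $G_X^0$ is therefore supported in $I(f)$, and so commutes with $f$. By the second fact, $\langle f\rangle$ has finite index in the centraliser of $f$. Hence $G_X^0$ is finite, and $G$ satisfies (3) by Theorem B.

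Suppose $G$ is not virtually free, and take $N,N'$ from Lemma 11. By the third fact, $N$ contains a loxodromic element. A finite-index subgroup of $N'$ centralises it, so $N'$ is virtually cyclic. This contradicts the third fact.

The remaining assertions follow because a word-hyperbolic group is virtually cyclic or acylindrically hyperbolic, and a one-ended group is not virtually free. ∎

### Proof of Corollary C

(a) Since $\mathbb Z\wr\mathbb Z$ contains $\mathbb Z^2$, we may assume that the group satisfies (3) and is not virtually free. In Lemma 11, choose $a\in N\setminus K$, and then $b\in N'\setminus K$ commuting with $a$. Their images in $G_1/K$ generate $\mathbb Z^2$, so $\langle a,b\rangle\cong\mathbb Z^2$.

(b) Such a free product is infinite dihedral or acylindrically hyperbolic. Apply Theorem A.

(c) A group of finite cohomological dimension is torsion-free and has no free abelian subgroup of infinite rank. So it contains no lamplighter. Apply Theorem B to a finite-index subgroup of finite cohomological dimension; the finite kernel is then trivial. ∎

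## 8. Proof of Theorem D

We construct a central extension of a Mihailova fibre product. The use of fibre products over groups without finite quotients goes back to Platonov and Tavgen'.

**Two modules.** Let $B$ be the $V$-module of continuous functions $\mathfrak C\to\mathbb F_2$. Let $\mathbf 1$ be the nonzero constant function, and write $\phi\mapsto\bar\phi$ for the quotient map to $M=B/\langle\mathbf 1\rangle$. The formula
$$(\phi,g)(i,x)=(i+\phi(gx),\,gx)$$
defines a faithful action of $B\rtimes V$ on $\mathbb F_2\times\mathfrak C$. Identifying $(i,x)$ with the sequence $ix$ embeds $B\rtimes V$ in $V$.

Let $\Lambda=\mathrm{SL}_2(\mathbb F_5)$, the fundamental group of the Poincaré homology sphere. Its integral homology satisfies $H_1=H_2=0$ and $H_3=\mathbb Z/120$. In particular, every central extension of $\Lambda$ splits.

Embed $\Lambda$ in $V$ so that it permutes the parts of a partition of $\mathfrak C$ into $120$ cylinders freely and transitively. Then $B$ is a free $\mathbb F_2\Lambda$-module, so $H^n(\Lambda,B)=0$ for $n>0$. The long exact sequence gives
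$$H^2(\Lambda,M)\cong H^3(\Lambda,\mathbb F_2)\ne0.$$

**An extension.** Let $D\le\Lambda$ have order $3$. Form the amalgam $Q=\Lambda*_DV$, identifying $D$ with its image in $V$. From now on, $\Lambda$ denotes the left factor. The group $Q$ acts on $B$ and $M$ through the natural map $Q\to V$.

The group $V$ is finitely presented, infinite and simple, and $D$ normally generates $\Lambda$. So $Q$ is finitely presented and has no proper finite-index subgroup.

Since $H^2(D,M)=0$, the Mayer–Vietoris sequence shows that $H^2(Q,M)\to H^2(\Lambda,M)$ is onto. So there is an extension
$$1\to M\to E\to Q\to1$$
that does not split over $\Lambda$.

**The group.** Choose a finitely generated free group $\Phi$, a surjection $\pi:\Phi\to Q$, and a homomorphism $\lambda:\Phi\to E$ lifting $\pi$. The fibre product
$$P=\{(u,v)\in\Phi\times\Phi:\pi(u)=\pi(v)\}$$
is generated by the diagonal and the pairs $(r,1)$, where $r$ runs over a finite set of defining relators of $Q$. So $P$ is finitely generated. It acts on $B$ and $M$ through $Q$.

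The map $c:P\to M$ given by $c(u,v)=\lambda(u)\lambda(v)^{-1}$ satisfies $c(pp')=c(p)+p\,c(p')$. Hence
$$G=\{(\phi,p)\in B\rtimes P:\bar\phi=c(p)\}$$
is a group. It is a central extension of $P$ by the involution $\zeta=(\mathbf 1,1)$, so it is finitely generated. It embeds in $\Phi\times\Phi\times(B\rtimes V)$, and hence in $V$. It satisfies (3), so it is poly-context-free by Theorem B.

**Every finite-index subgroup contains $\zeta$.** Suppose that one does not. Then it is the graph of a cocycle $\tilde c:P_1\to B$ lifting $c$, where $P_1$ has finite index in $P$.

Let $\Phi_1$ be the projection of $P_1$ to the first factor, and let $L=\{u:(u,1)\in P_1\}$. Then $L\lhd\Phi_1$, and $L$ has finite index in $\ker\pi$. So the map $Q_1=\Phi_1/L\to Q$ has finite kernel. Its image has finite index, so it is onto.

The centraliser of this finite kernel has finite index in $Q_1$. It therefore also maps onto $Q$, and it does so with central kernel. Since central extensions of $\Lambda$ split, the inclusion $\Lambda\to Q$ lifts to $Q_1$.

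Define $\theta:L\to B$ by $\theta(u)=\tilde c(u,1)$. Since $L$ acts trivially on $B$, the cocycle identity shows that $\theta$ is a $\Phi_1$-equivariant homomorphism. It lifts $\lambda|_L:L\to M$. Therefore
$$E_1=(B\rtimes\Phi_1)\big/\{(-\theta(u),u):u\in L\}$$
is an extension of $Q_1$ with kernel $B$. The map $(\phi,u)\mapsto\bar\phi\,\lambda(u)$ induces a homomorphism $E_1\to E$ covering $Q_1\to Q$.

As $H^2(\Lambda,B)=0$, the lift $\Lambda\to Q_1$ lifts further to $E_1$. Composing with $E_1\to E$ splits $E$ over $\Lambda$, a contradiction.

So $G$ is not residually finite. Every group that is virtually a subgroup of a direct product of free groups is residually finite, so $G$ is a counterexample to Brough's conjecture. ∎
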